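\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb}
\def\AA{{\mathbb A}}
\def\CC{{\mathbb C}}
\def\GG{{\mathbb G}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\pt{{\bullet}}
\def\Acal{{\mathcal A}}
\def\Bcal{{\mathcal B}}
\def\Dcal{{\mathcal D}}
\def\Ecal{{\mathcal E}}
\def\Fcal{{\mathcal F}}
\def\Hcal{{\mathcal H}}
\def\Lcal{{\mathcal L}}
\def\Mcal{{\mathcal M}}
\def\Ncal{{\mathcal N}}
\def\Ocal{{\mathcal O}}
\def\Rcal{{\mathcal R}}
\def\Xcal{{\mathcal X}}
\def\Zcal{{\mathcal Z}}
\newcommand\pic{\operatorname{Pic}}
\newcommand\proj{\operatorname{Proj}}
\newcommand\sym{\operatorname{Sym}}
\newcommand\GL{\operatorname{GL}}
\newcommand\SL{\operatorname{SL}}
\newcommand\Gr{\operatorname{Gr}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\End{\operatorname{End}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\ch{\operatorname{ch}}

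\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\title{A tautological stratification of $\Fcal_g$ for $g\le 9$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove for $g\le 9$ that the rational Chow ring of the moduli space $\Fcal_g$ of quasi-polarized K3 surfaces of genus $g$ is finite dimensional and spanned by Noether--Lefschetz loci. The proof gives a stratification in which every stratum is open in a Noether--Lefschetz locus and is the orbit space of a linear family of equations. For the locus of surfaces with an elliptic pencil of degree at most $4$, the same conclusion holds in every genus.
\end{abstract}
\maketitle

\section*{Introduction}

A theorem of Pandharipande and Yin \cite{PY} says that on the moduli space $\Fcal_g$ of K3 surfaces with a primitive quasi-polarization of degree $2g-2$, the $\kappa$-classes of Marian, Oprea and Pandharipande \cite{MOP} can be expressed in terms of Noether--Lefschetz loci. So the tautological ring $R^\pt(\Fcal_g)$ is the span of these loci in the rational Chow ring $A^\pt(\Fcal_g)$, and one would like to know when the two rings are equal. They always agree in codimension one, by Bergeron, Li, Millson and Moeglin \cite{BLMM}. Equality in all codimensions was proved for $g=2$ by Canning, Oprea and Pandharipande \cite{COP}, who used the work of Canning and Kong \cite{CK} on elliptic K3 surfaces with a section and who name quartic surfaces as the next case to study. We know of no other genus for which it appears in the literature. For the moduli space of curves, Canning and Larson \cite{CL} have carried the corresponding statement up to genus $9$.

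We shall prove that
\[
A^\pt(\Fcal_g)=R^\pt(\Fcal_g)\quad\text{for }2\le g\le 9,
\]
that is, in all degrees up to $16$, and that these rings are finite dimensional (Corollary \ref{cor:main}). In this range the Noether--Lefschetz loci also span the pure part of the rational cohomology. We do not determine the relations among them.

The natural open stratum consists of the surfaces that are complete intersections or sections of a Mukai variety. Greer, Li and Tian \cite{GLT} used it to study the Picard group. In higher codimension there are two difficulties. First, we need a Mukai model for every surface in this stratum, singular ones included, whereas the complete proof of Mukai's classification in \cite{BKM} assumes Picard number one. We deduce what we need from his theorems on curves. Second, the equations of the remaining surfaces involve vector bundles whose isomorphism type may jump in the wrong codimension, so that the formulas for degeneracy loci do not apply. Here we show that the jumping loci are themselves Noether--Lefschetz loci. The reason is that the sections of a rigid sheaf survive every deformation that preserves the Picard group.

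The method of covering a moduli space by orbit spaces goes back, in the case of curves, to Mumford and Faber. On the open stratum we control the characteristic classes by applying Grothendieck--Riemann--Roch to the bundle of quadrics, as Fontanari and Looijenga \cite{FL} do for curves of genus $5$ and Canning and Larson \cite{CL} for genus $7$, $8$ and $9$. The stratification by splitting types also has its counterpart for curves in \cite{CL}, and the scrolls containing special K3 surfaces are studied by Johnsen and Knutsen \cite{JK}.

Section 1 contains everything that does not depend on the genus, including the treatment of elliptic pencils. Sections 2 and 3 deal with $g\le 5$ and $6\le g\le 9$. We work over $\CC$, and Chow groups and cohomology have rational coefficients.
\\

\emph{Notation.} A point of $\Fcal_g$ is written $(X,L)$, with $X$ smooth. The \emph{degree} of a class is its product with $L$. A class is \emph{isotropic} if its square is $0$ and a \emph{root} if its square is $-2$. An \emph{ADE surface} is one with at most rational double points.

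We use the following results of Saint-Donat \cite{SD}. A nef and big line bundle is globally generated unless it has product $1$ with an isotropic class. If $g\ge 3$ and there is no isotropic class of degree $1$ or $2$, then $L$ maps $X$ birationally onto a projectively normal ADE surface $\bar X\subset\PP^g$. If moreover $g\ge 5$, then the ideal of $\bar X$ is generated by quadrics, unless there is an isotropic class of degree $3$, or $g=6$ and there is a class of square $2$ and degree $5$.
\\

Our tool for computing Chow groups is a variant of a result of Vistoli \cite{Vi}.

\begin{lemma}\label{lemma:orbit}
Let a connected linear algebraic group $G$ act on a smooth irreducible variety $U$ with orbits of constant dimension, and let $p:U\to S$ be a surjective morphism whose fibers are the orbits. Let $\Zcal$ be a smooth irreducible Deligne--Mumford stack and $\phi:\Zcal\to[U/G]$ a morphism for which the induced map $\nu:\Zcal\to S$ is proper, quasi-finite and onto. Then $\nu_*\phi^*:A_G^\pt(U)\to A_\pt(S)$ is onto.
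\end{lemma}
\begin{proof}
Let $Y\subset S$ be a closed irreducible subvariety of codimension $c$ and $W$ the component of $p^{-1}Y$ that dominates it. Then $W$ is invariant and of codimension $c$. Its preimage in $\Zcal$ lies over $Y$ and dominates $Y$, and so has codimension $c$ as well. Hence $\phi^*[W]$ is a positive combination of the components of this preimage, and $\nu_*\phi^*[W]$ is a positive multiple of $[Y]$.
\end{proof}

We call such a $U$ a \emph{linear family over $S$} if, equivariantly for a Levi subgroup of $G$, it is open in a representation or in a vector bundle over an open subset of a representation. By homotopy invariance and excision, $A^\pt(BG)\to A^\pt_G(U)$ is then onto. So $A_\pt(S)$ is finite dimensional and spanned by the direct images of the characteristic classes of the $G$-bundle on $\Zcal$ defined by $\phi$.

\section{Results that hold in every genus}

\subsection*{Tautological classes}
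Let $N$ be a primitive sublattice of signature $(1,\rho-1)$ of the K3 lattice. We divide its period domain by the isometries that fix $N$ pointwise and write $Z_N$ for a connected component of the quotient. It has dimension $20-\rho$, and $\Fcal_g=Z_{\ZZ L}$. An inclusion $N\subset N'$ gives a finite morphism $Z_{N'}\to Z_N$, whose image is called a \emph{Noether--Lefschetz locus}. Let $R^\pt(Z_N)\subset A^\pt(Z_N)$ be the span of these loci. It contains the Hodge class $\lambda$ by \cite[Theorem 1.2]{BKPS}. It is a subring by the excess intersection formula, because the excess bundles are, on a finite cover, sums of copies of the dual of the Hodge bundle. We call its elements, and their restrictions to open subsets, \emph{tautological}.

We recall the moduli interpretation from \cite{AE}. A \emph{wall} is a hyperplane of $N\otimes{\mathbb R}$ orthogonal to a root $\beta$ of the K3 lattice for which $N+\ZZ\beta$ is hyperbolic. The walls are locally finite in the positive cone. Fix $H\in N$ with $H^2>0$ and on no wall. The points of $Z_N$ are then the isomorphism classes of K3 surfaces $X$ with an embedding $N\subset\pic X$ of the given type for which $H$ is nef. Contracting the curves orthogonal to $N$ gives ADE surfaces. These form a smooth separated Deligne--Mumford stack with coarse space $Z_N$. Over a finite gerbe $\Zcal_N$ on this stack, the universal surface $\pi:\Xcal\to\Zcal_N$ carries a line bundle $\Mcal$ for every $M\in N$. We take $\Mcal$ additive in $M$, with $\det\pi_*\Mcal$ trivial for the members of a basis of $N$ consisting of ample classes. We need two facts.

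\begin{enumerate}
\item[(A)] $\ch(R\pi_*\Mcal)$ is tautological for every $M\in N$.
\item[(B)] If $\dim Z_N\ge 3$, then $A^1(Z_N)=R^1(Z_N)$.
\end{enumerate}

Fact (B) is from \cite{BLMM}; see \cite[\S 0.2]{PY} for this formulation. Fact (A) follows by Grothendieck--Riemann--Roch from the main theorem of \cite{PY}, which is proved there for every $N$: the direct image of a monomial in their canonical divisor classes and in $c_2$ of the relative tangent bundle lies in $R^\pt(Z_N)$. (They use the stack of minimal resolutions, which has the same rational Chow ring. Their divisor classes differ from ours by classes on the base, and these are tautological by Grothendieck--Riemann--Roch in degree one.)

We say that a locally closed subset $S$ of some $Z_\Lambda$ is \emph{tautological} if $A_\pt(S)$ is spanned by the restrictions of finitely many Noether--Lefschetz loci contained in $\bar S$. This property passes to open subsets. By excision it holds for a set that is filtered by closed subsets with tautological differences. It also holds for the image of a finite disjoint union of tautological sets under a finite map induced by inclusions of lattices.

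Lemma \ref{lemma:orbit} will be applied as follows. Suppose that $\bar S$ is the image of $Z_N$, and let $\Zcal^\circ\subset\Zcal_N$ be the preimage of $S$. We choose the polarizing class in $N$ so close to the ray of the one in $\Lambda$ that the latter is nef on all fibers. Then $S$ is tautological as soon as there is a linear family $U$ over $S$ and a lift $\Zcal^\circ\to[U/G]$ with tautological characteristic classes. The next lemma supplies most of these classes.

\begin{lemma}\label{lemma:sections}
Let $M\in N$ and let $\Zcal^\circ\subset\Zcal_N$ be an open substack on which $h^0(M)$ is constant. Then the vector bundle $\pi_*\Mcal$ on $\Zcal^\circ$ has tautological Chern classes.
\end{lemma}
\begin{proof}
We may assume that $h^0(M)>0$. A very general fiber is smooth with Picard group $N$. On it, write $M=M_0+\sum R_i$, where $M_0$ is the moving part and the $R_i$ are smooth rational curves. Each $R_i$ remains effective on every fiber, so $h^0(M_0)\le h^0(M)$ everywhere. By semicontinuity we have equality.

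If $M_0^2>0$, this says that $h^0(M_0)=\chi(M_0)$ on all fibers, and so $\pi_*\Mcal_0=R\pi_*\Mcal_0$. If $M_0=kF$ with $F$ an elliptic pencil and $k\ge 1$, then $h^0(kF)=k+1$ forces $h^0(F)=2=\chi(F)$, because the fibers are integral. In that case $\pi_*\Mcal_0$ is the $k$th symmetric power of the derived direct image of the line bundle attached to $F$. The remaining case is $M_0=0$. So by (A), $\ch(\pi_*\Mcal_0)$ is always tautological.

The sheaf $\ell_i=\pi_*\Rcal_i$ is reflexive of rank one, hence invertible. The higher direct images of $\Rcal_i$ vanish wherever the Picard group equals $N$, and so they are supported on Noether--Lefschetz divisors. It follows from (A) that $c_1(\ell_i)$ is tautological. Finally, the multiplication map $\pi_*\Mcal_0\otimes\bigotimes_i\ell_i\to\pi_*\Mcal$ is a map of vector bundles of equal rank which is fiberwise injective outside a set of codimension two. It is therefore an isomorphism.
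\end{proof}

\subsection*{Rigid sheaves}
An object $P$ of the bounded derived category of a K3 surface is \emph{rigid} if $\Ext^1(P,P)=0$. Liu \cite{Liu} has used stability conditions to compute the cohomology of a stable rigid bundle from lattice data. We need only the following qualitative statement, for which there is a direct proof.

\begin{proposition}\label{prop:rigid}
Let $\Xcal$ be a smooth projective family of K3 surfaces over $\CC[[t]]$ to which every line bundle on the special fiber $X$ extends. Then a rigid coherent sheaf on $X$ has a unique flat extension to $\Xcal$ up to isomorphism, and all its global sections extend.
\end{proposition}
\begin{proof}
By an extension of a complex we mean a perfect complex on $\Xcal$ that restricts to it. If $\Acal,\Bcal$ extend $A,B$ and $\Ext^1(A,B)=0$, then $\Ext^1(\Acal,\Bcal)=0$ by Nakayama's lemma, and so every morphism $A\to B$ extends. In particular, any two extensions of a rigid object are related by an isomorphism that is the identity on $X$.

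Consider a triangle $A\to P\to B$ with $P$ rigid and $\Hom(A,B)=0$. By Serre duality, $\Ext^2(B,A)=0$. This has two consequences.

(i) \emph{$A$ and $B$ are rigid.} This is Mukai's lemma \cite{Mu87}. In the spectral sequence that computes $\Ext^\pt(P,P)$ from the triangle, the only differential into $\Ext^1(A,A)\oplus\Ext^1(B,B)$ comes from $\Hom(A,B)$, and the only one out of it goes to $\Ext^2(B,A)$.

(ii) \emph{If $A$ and $B$ extend, then so does the triangle}, for the morphism $B\to A[1]$ extends.

We first show that a rigid sheaf $P\neq 0$ extends. Among the nonzero subsheaves of $P$ of least dimension, let $P_1$ be the maximal destabilizing one in the sense of Gieseker. Choose a stable $T\subset P_1$ with the same reduced Hilbert polynomial, and let $A\subset P_1$ be maximal among the iterated extensions of copies of $T$. Then $\Hom(A,P/A)=0$, so $A$ and $P/A$ are rigid. It follows that $\chi(T,T)>0$. As this number is even and $T$ is simple, $T$ is rigid and $A$ is a direct sum of copies of $T$. The obstructions to extending $T$ lie in $\Ext^2(T,T)$, on which the trace is injective, and their traces are the obstructions for $\det T$ (see \cite{HT}). So $T$ extends to all orders, and hence to $\Xcal$. By noetherian induction $P/A$ extends, and by (ii) so does $P$.

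Now let $A=H^0(P)\otimes\Ocal_X$ and let $B$ be the cone of the evaluation map $A\to P$. Since $H^1(\Ocal_X)=0$, we have $\Hom(A,B)=0$, and so $B$ is rigid. Applying (i) to $\Hcal^{-1}(B)[1]\to B\to\Hcal^0(B)$, we find that both cohomology sheaves of $B$ are rigid. Thus they extend, and by (ii) so do $B$ and the triangle $A\to P\to B$. In particular, the evaluation map extends.
\end{proof}

\begin{corollary}\label{cor:NL}
Let $S\subset Z_\Lambda$ be irreducible and locally closed. Suppose that $S$ is defined, inside an open subset of $Z_\Lambda$, by prescribing $h^0$ for a collection of rigid sheaves that vary flatly with the surface. Then $\bar S$ is a Noether--Lefschetz locus.
\end{corollary}
\begin{proof}
Let $X$ represent a very general point of $S$ and put $N=\pic X$. There are only countably many Noether--Lefschetz loci, so $S$ lies in the image of $Z_N$. Choose a formal arc in the deformation space of $(X,N)$ that is Zariski dense in $Z_N$. Proposition \ref{prop:rigid}, applied to this arc, shows that the generic point of $Z_N$ maps to $S$.
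\end{proof}

\subsection*{Two series of divisors}
We denote by $\Ecal_g^d\subset\Fcal_g$ the locus of surfaces with an isotropic class of degree between $1$ and $d$. For $g\ge 3$ we define $\Dcal_g^d$ in the same way with classes of square $2$. Each is a finite union of images of varieties $Z_\Lambda$, where $\Lambda$ is the saturation of the span of $L$ and of a primitive class $C$ with $C^2\in\{0,2\}$ and $L\cdot C>0$. We always describe $Z_\Lambda$ by means of $H=L+mC$ with $m$ large.

\begin{lemma}\label{lemma:chamber}
For $m$ large, $H$ lies on no wall, and $H$ is nef on a surface precisely when $C$ is nef and $L$ is nonnegative on the curves orthogonal to $C$. If in addition the surface has no class of square $C^2$ and of positive degree less than $L\cdot C$, then $L$ is nef.
\end{lemma}
\begin{proof}
Put $d=L\cdot C$. If $\beta$ is a root with $\Lambda+\ZZ\beta$ hyperbolic, then its projection to $\Lambda\otimes\QQ$ has square at least $-2$. In terms of $a=C\cdot\beta$ and $b=L\cdot\beta$, this reads
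\begin{equation}\label{eq:root}
\frac{2dab-L^2a^2-C^2b^2}{d^2-L^2C^2}\ge -2.
\end{equation}
There are only finitely many solutions with $a\ne 0$ and $ab\le 0$. So only finitely many walls lie between $L$ and $C$, and the first assertion follows. Suppose now that a smooth rational curve $R$ has $L\cdot R<0$. Then $C\cdot R>0$, and the reflected class $C+(C\cdot R)R$ has smaller degree than $C$. That degree is positive, since the class is a nonzero element of the closed positive cone.
\end{proof}

\subsection*{Elliptic pencils}
Let the class $C$ above be isotropic of degree $d\le 5$; we now call it $F$. It defines a genus one fibration $f:X\to\PP^1$ on which $L$ is relatively nef. Put $E=f_*L$, a bundle of rank $d$, and let $Q$ be the kernel of $\sym^2E\to f_*L^2$. We stratify $Z_\Lambda$ by the splitting types of $E$ and $Q$. By semicontinuity, the strata are the successive differences of a finite filtration by closed subsets. The case $d=1$ of the next proposition is due to Canning and Kong \cite{CK}.

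\begin{proposition}\label{prop:pencil}
A stratum $S\subset Z_\Lambda$ is tautological if $d\le 4$. For $d=5$ it is tautological if the summands of $Q$ have at most two distinct degrees or if $\dim S\ge 3$.
\end{proposition}
\begin{proof}
\emph{The equations.} The ADE surface $X'=\proj\bigoplus_n f_*L^n$ is obtained by contracting the curves orthogonal to $\Lambda$. Its fibers over $\PP^1$ have trivial dualizing sheaf and $h^0(\Ocal)=1$. For $n\ge 1$ we have $R^1f_*L^n=0$, so $f_*L^n$ commutes with base change.

For $d=1$, $X'$ is a Weierstrass model, and $L$ is the class of its section plus a multiple of $F$ determined by $g$. For $d\ge 2$, no isotropic class has product $1$ with $H+2F$, and so $L$ is globally generated on each fiber. The section ring of a fiber is then a Gorenstein ring with an Artinian reduction of Hilbert function $(1,d-2,1)$. Hence every fiber is a double cover of a line, a plane cubic, an intersection of two quadrics, or, by Buchsbaum--Eisenbud \cite{BE}, the zero scheme of the Pfaffians of a skew $5\times 5$ matrix of linear forms. These minimal resolutions are pure, and the skew form comes from the product on the Tor algebra. So they globalize over any base, just as for finite covers in \cite{CE, Ca}. We find that $X'$ is given by a section $\psi$ of the following bundle $W$ on $\PP^1$, where $K$ is a line bundle:
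\[
\begin{array}{c|l|l}
d & W & K\\ \hline
1 & K^4\oplus K^6 & (R^1f_*\Ocal_X)^*\\
2 & \sym^4E\otimes K^{-2} & f_*L^2/\sym^2E\\
3 & \sym^3E\otimes K^{-1} & \ker(\sym^3E\to f_*L^3)\\
4 & \sym^2E\otimes Q^* & \\
5 & \wedge^2Q\otimes E\otimes K^{-1} & \text{the last syzygy; } K^2\cong\det Q
\end{array}
\]
The rank of $Q$ is $0$ for $d\le 3$, $2$ for $d=4$ and $5$ for $d=5$.

\emph{The linear family.} On $S$ these bundles have a fixed type. Let $G$ be the semidirect product of $\GL_2$ with the automorphism groups of those among $E,Q,K$ that occur in $W$. Let $U\subset H^0(W)$ be the open set of sections that define a flat family of curves whose total space is an ADE surface. As $U$ is connected and contains $\psi$, all these surfaces are K3 surfaces with an embedding of $\Lambda$ of the given type. By Lemma \ref{lemma:chamber} we get a surjective morphism $U\to S$. Its fibers are the $G$-orbits, since $\psi$ is recovered from $(X,L,F)$. That triple has a finite automorphism group. So the identity component of a stabilizer acts trivially on $\PP^1$ and by scalars on the bundles, and hence trivially on $H^0(W)$. The orbits therefore have constant dimension, and $U$ is a linear family over $S$. In particular, $S$ is irreducible.

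\emph{The closure of $S$.} The type of $E$ is determined by the numbers $h^0(L+kF)$, and line bundles are rigid. For $d\ge 4$, let $P$ be the kernel of $f^*E\to L$. It is stable on a smooth fiber, hence simple, and
\[
\chi(P,P)=\chi(f^*E,f^*E)-2\chi(f^*E,L)+\chi(L,L)=2d^2-2d^2+2=2.
\]
So $P$ is rigid. Since $f_*(P\otimes L)=\wedge^2E\oplus Q$, the numbers $h^0(P\otimes(L+kF))$ then determine the type of $Q$. By Corollary \ref{cor:NL}, $\bar S$ is the image of some $Z_N$.

\emph{The characteristic classes.} Over the preimage $\Zcal^\circ\subset\Zcal_N$ of $S$, the construction of $\psi$ gives a lift $\Zcal^\circ\to[U/G]$. The fibration now has as its base a bundle $\PP V$, where $V$ has fiber $H^0(F)$. The bundles $E$ and $Q$ on $\PP V$ have filtrations with quotients $E_j\otimes\Ocal(j)$ and $Q_j\otimes\Ocal(j)$, where $E_j$ and $Q_j$ are bundles on $\Zcal^\circ$. Likewise $K=K_0\otimes\Ocal(\deg K)$. We must show that $V$, $E_j$, $Q_j$ and $K_0$ have tautological Chern classes.

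For $V$ this is (A). The bundle with fiber $H^0(L-kF)$ has class $\sum_{j\ge k}E_j\otimes\sym^{j-k}V$, so for $E_j$ it follows from Lemma \ref{lemma:sections} by descending induction on $j$.

Call a class on $\PP V$ tautological if it is a polynomial in $h=c_1(\Ocal(1))$ with tautological coefficients. Beilinson's resolution expresses a class in the K-theory of $\PP V$ through its direct image and that of its twist by $\Ocal(-1)$. So by (A), $\ch(Rf_*\Lcal^n)$ is tautological for all $n$. The relative minimal resolution then shows that $\ch K$ and $\ch Q=\sum_je^{jh}\ch Q_j$ are tautological. This settles $K_0$.

At most two of the $Q_j$ have rank greater than one. If more than two are nonzero, then $\dim S\ge 3$ by hypothesis, and (B) applies to those of rank one. So in all cases there are $i<j$ such that only $Q_i$ and $Q_j$ remain and $e^{ih}\ch Q_i+e^{jh}\ch Q_j$ is tautological. Twist by $\Ocal(-i-1)$ and take the direct image. The first term disappears and the second becomes $\ch Q_j\cdot\ch(\sym^{j-i-1}V)$. Hence $\ch Q_j$ is tautological, and then so is $\ch Q_i$.
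\end{proof}

\begin{corollary}\label{cor:pencil}
For every $g\ge 2$, the Chow groups of $\Ecal_g^4$ are spanned by finitely many Noether--Lefschetz loci.
\end{corollary}

\section{The case $g\le 5$}

In this range one more stratum suffices. For $g=2$ the result is in \cite{COP}.

\begin{theorem}\label{thm:low}
For $2\le g\le 5$, both $\Ecal_g^4$ and $\Fcal_g\setminus\Ecal_g^4$ are tautological.
\end{theorem}
\begin{proof}
In view of Corollary \ref{cor:pencil}, only the open part remains. By Saint-Donat, its surfaces have as ADE model a double plane branched along a sextic, a quartic, the intersection of a quadric and a cubic, or the intersection of three quadrics, for $g=2,3,4,5$ respectively. Let $U$ be the set of systems of equations that define such a surface outside $\Ecal_g^4$. It is open in a vector space. Let $G$ be generated by the changes of coordinates and the changes of generators of the ideal. Then $U$ is a linear family over $\Fcal_g\setminus\Ecal_g^4$, and the universal surface defines a lift to $[U/G]$.

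The characteristic classes are the Chern classes of the bundles of minimal generators and of minimal relations of the algebra $\bigoplus_n\pi_*\Lcal^n$. As this algebra is a complete intersection, the Koszul complex expresses these bundles in K-theory through the $\pi_*\Lcal^n$ and their symmetric and exterior powers. So their Chern classes are tautological by (A).
\end{proof}

\section{The case $6\le g\le 9$}

Put $c=4$ if $g=6,7$ and $c=5$ if $g=8,9$. Then $c^2<2(2g-2)$, so that $\Dcal_g^c$ is empty by the Hodge index theorem. We write $\Fcal_g^\circ$ for the complement of $\Ecal_g^c\cup\Dcal_g^{c+2}$.

\begin{theorem}\label{thm:high}
For $6\le g\le 9$, the successive differences of the filtration
\[
\Fcal_g\supset\Ecal_g^c\cup\Dcal_g^{c+2}\supset\Ecal_g^c\cup\Dcal_g^{c+1}\supset\Ecal_g^c\supset\Ecal_g^4\supset\emptyset
\]
are tautological.
\end{theorem}

Corollary \ref{cor:pencil} takes care of $\Ecal_g^4$. We go through the other differences from right to left.

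\begin{proof}[Proof that $\Ecal_g^5\setminus\Ecal_g^4$ is tautological for $g=8,9$]
Let $S$ be a stratum as in Proposition \ref{prop:pencil}, with $d=5$, that contains a surface outside $\Ecal_g^4$. It suffices to show that $\dim S\ge 3$ when $Q$ has summands of at least three distinct degrees. By Riemann--Roch, $E$, $Q$ and $K$ have degrees $g-4$, $2g-12$ and $g-6$, whence $\chi(W)=70$. The stabilizers in $G$ have dimension $3$, and so
\begin{equation}\label{eq:dim}
\begin{split}
\dim S&=h^0(W)-h^0(\End E)-h^0(\End Q)-2\\
&=18+h^1(W)-h^1(\End E)-h^1(\End Q).
\end{split}
\end{equation}
Let $e_1\ge\dots\ge e_5$ and $a_1\ge\dots\ge a_5$ be the splitting types of $E$ and $Q$.

On our surface $L$ is nef by Lemma \ref{lemma:chamber}, and $\bar X$ is an intersection of quadrics. A general fiber of $f$ maps to an irreducible quintic curve on $\bar X$. This curve spans a $\PP^4$, for otherwise the quadrics through it would have a plane or a quadric surface in common. So $e_5\ge 0$. Since $L-e_1F$ is effective, $5e_1\le 2g-2$. It follows that $h^1(\End E)$ is at most $6$ for $g=8$ and at most $9$ for $g=9$, the extreme types being $(2,2,0,0,0)$ and $(3,2,0,0,0)$.

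A quadric through the generic fiber has rank at least $3$. For the one given by $\Ocal(a_1)\subset\sym^2E$, this requires $a_1\le 2e_2$ and $a_1\le e_1+e_3$. Thus $3a_1\le 2(g-4)$, that is, $a_1\le g-6$.

The four entries $\psi_{i5}\in H^0(E(a_i+a_5-g+6))$ span at least three dimensions on the generic fiber. Otherwise four of the five Pfaffians would vanish on a plane, and the fiber would contain a conic. Three independent entries give a subsheaf of $E$ of rank $3$, whose degree is at most $g-4$. Hence $3(g-6-a_5)-a_1-a_2-a_3\le g-4$, which amounts to $a_4\le 2a_5+2$.

These inequalities leave few types with at least three distinct degrees. For $g=8$ they are $(2,1,1,0,0)$ and $(2,2,1,0,-1)$, with $h^1(\End Q)$ equal to $2$ and $7$, and \eqref{eq:dim} gives $\dim S\ge 5$. For $g=9$ they are listed below, together with the lower bound $5(1-a_4-a_5)$ for $h^1(W)$ that comes from the summand $E(a_4+a_5-3)$:
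\[
\begin{array}{c|c|c}
(a_i) & h^1(\End Q) & 5(1-a_4-a_5)\\ \hline
(2,2,1,1,0) & 2 & 0\\
(3,1,1,1,0) & 5 & 0\\
(3,2,1,0,0) & 7 & 5\\
(3,2,2,0,-1) & 11 & 10\\
(3,3,1,0,-1) & 13 & 10\\
(3,3,2,-1,-1) & 16 & 15
\end{array}
\]
So in this case $\dim S\ge 18-9-5=4$.
\end{proof}

The next step uses a vanishing theorem of Knutsen and Lopez \cite{KL}: an effective class $M$ with $M^2>0$ on a K3 surface has $H^1(M)=0$, unless $M\cdot\beta\le -2$ for some effective root $\beta$.

\begin{proof}[Proof that $\Dcal_g^d\setminus(\Ecal_g^c\cup\Dcal_g^{d-1})$ is tautological for $d=c+1,c+2$]
Let $D$ be a class of square $2$ and degree $d$, let $\Lambda$ be the corresponding lattice, and let $Z_\Lambda^\circ$ be the part of $Z_\Lambda$ that does not map to $\Ecal_g^c\cup\Dcal_g^{d-1}$. We must show that $Z_\Lambda^\circ$ is tautological.

\emph{The equations.} Let $X$ represent a point of $Z_\Lambda^\circ$. By Lemma \ref{lemma:chamber}, $D$ and $L$ are nef. They are also globally generated. For $L$ this is clear. If an isotropic $F$ had $D\cdot F=1$, then $D-F$ would be isotropic too, and one of the two would have positive degree at most $d/2\le c$. So $D$ defines a morphism $\sigma:X\to\PP^2$ of degree $2$.

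If $\beta$ is a root orthogonal to $D$, then the classes $D\pm\beta$ are isotropic of positive degree. That degree is at least $c+1\ge d-1$, and so $|L\cdot\beta|\le 1$. Since the walls are locally finite near $D$, every effective root has product at least $-1$ with $mD\pm L$ when $m$ is large. Thus $H^1(mD\pm L)=0$, which means that $R^1\sigma_*L^{\pm1}=0$. By duality, $E=\sigma_*L$ is then locally free. It has rank $2$ and first Chern class $d-3$.

The surjection $\sigma^*E\to L$ maps $X$ birationally onto a divisor $X'$ in the threefold $Y=\PP(E)$, and this map is an embedding wherever $\sigma$ is finite. The class $K_Y+X'$ is a pull-back from $\PP^2$ and is trivial on $X$ away from the curves contracted by $\sigma$. Intersecting with $D$, we see that it is zero. So $X'$ is anticanonical. As $X$ and $X'$ both have trivial dualizing sheaf, the conductor and the discrepancies vanish, and $X'$ is an ADE surface.

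We claim that $H^i(Y,-K_Y)=0$ for $i>0$. This group equals $H^i(X,2L+(6-d)D)$, and for $d\le 6$ that class is nef and big. For $d=7$ we have $L^2\ge 14$. An effective root with $(2L-D)\cdot\beta\le -2$ would have $b\ge 0$ and $a\ge 2b+2$ in the notation of \eqref{eq:root}. The left side of \eqref{eq:root} would then be at most $-14a(a-b)/21\le -56/21$, which is impossible. The claim follows.

\emph{The linear family.} We stratify $Z_\Lambda^\circ$ by the function $k\mapsto h^0(L+kD)=h^0(E(k))$. There are finitely many strata, since this function is independent of the point for $|k|$ large. Fix a stratum $S$ and an $n$ such that $E$ is $n$-regular on all of $S$. Put $B_k=H^0(E(k))$ and consider the evaluation sequence
\[
0\to A\to B=\bigoplus_{k\le n}B_k\otimes\Ocal(-k)\to E\to 0.
\]
We have $H^1(A(k))=0$ for all $k$. So $A$ is a sum of line bundles by Horrocks' criterion, and their degrees depend only on $S$.

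Now regard $A$ and the spaces $B_k$ as fixed. Let $U_0\subset\Hom(A,B)$ be the open set of injections with locally free cokernel $E'$ such that $B_k\to H^0(E'(k))$ is bijective for $k\le n$ and $-K_{\PP(E')}$ has no higher cohomology. The spaces $H^0(-K_{\PP(E')})$ form a vector bundle over $U_0$. Let $U$ be its open subset of sections that define an ADE surface with moduli point in $Z_\Lambda^\circ$. On such a surface $\sigma_*L=E'$, so $U$ maps onto $S$. The group
\[
G=(\GL_3\ltimes\Aut A)\times\prod_k\GL(B_k)\times\GG_m
\]
acts on $U$, the last factor by scaling the section. The evaluation sequence and the divisor $X'$ are intrinsic to $(X,L,D)$, so the fibers of $U\to S$ are the orbits. Every stabilizer is a finite extension of the two-dimensional torus that comes from scaling $L$ and $D$. Hence $U$ is a linear family over $S$. By Corollary \ref{cor:NL}, $\bar S$ is the image of some $Z_N$.

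\emph{The characteristic classes.} The vanishing statements above show that the construction commutes with base change. So it gives a lift to $[U/G]$ of the preimage of $S$ in $\Zcal_N$. The bundles with fibers $H^0(D)$ and $H^0(L+kD)$ have tautological Chern classes by Lemma \ref{lemma:sections}. The evaluation sequence gives the same for the bundles with fibers $H^0(A(k))$, and hence, by induction, for the multiplicity bundles of the summands of $A$. Finally, by adjunction the line spanned by the equation of $X'$ has class $-\lambda$. So $S$ is tautological.
\end{proof}

For the open stratum we recall Mukai's description of canonical curves. For $g=7,8,9$, let $\Sigma$ be the spinor variety in $\PP^{15}$, the Grassmannian $\Gr(2,6)\subset\PP^{14}$ and the Lagrangian Grassmannian $\mathrm{LG}(3,6)\subset\PP^{13}$ respectively, and let $\hat\Sigma\subset\AA$ be its affine cone. For $g=6$ we take $\Sigma=\Gr(2,5)$ and place its cone $\hat\Sigma$ in the first summand of $\AA=\wedge^2\CC^5\oplus\CC$, where the last coordinate has weight $2$. In all cases $\hat\Sigma$ is Cohen--Macaulay of codimension $g-2$. Let $G_0$ be the group of graded automorphisms of $\AA$ that preserve $\hat\Sigma$; it is connected.

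A \emph{presentation} of a subscheme of codimension $g-2$ of $\PP^n$ is a graded polynomial map $i:\CC^{n+1}\to\AA$ for which the scheme $i^{-1}\hat\Sigma$ is its affine cone. Mukai \cite{Mu93, Mu95, Mu10} proves that a smooth canonical curve has a presentation if it is an intersection of quadrics ($g=6$), has no $g^1_4$ ($g=7$), has no $g^2_7$ ($g=8$), or has no $g^1_5$ ($g=9$). For $g\ge 7$ he also proves that any two presentations differ by an element of $G_0$.

The first of the next two lemmas is an instance of the passage from Brill--Noether general surfaces to Brill--Noether general curves, which Shatova \cite{Sh} treats in every genus. We give the short argument for our cases.

\begin{lemma}\label{lemma:curve}
If $(X,L)\in\Fcal_g^\circ$, then a smooth hyperplane section $C$ of $\bar X$ has a presentation.
\end{lemma}
\begin{proof}
For $g=6$ it is enough to note that $\bar X$ is an intersection of quadrics. Let $g\ge 7$. To a globally generated special line bundle $\xi$ of positive degree on $C$, Lazarsfeld \cite{La} attaches a bundle $P$ on $X$ with Mukai vector $(h^0(\xi),L,h^1(\xi))$ and $c_2(P)=\deg\xi$. It is generated by its sections outside a finite set and has $\Hom(P,\Ocal_X)=0$. So the determinant of a nonzero torsion free quotient of $P$ is nef and nonzero. If $h^0(\xi)h^1(\xi)>g$, then $P$ is not simple. It then has a torsion free quotient $P'$ of smaller positive rank whose slope with respect to $L$ is at most that of $P$.

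Suppose that $C$ has gonality at most $4$, or at most $5$ if $g=9$, and let $\xi$ compute it. Then $M=\det P'$ satisfies $L\cdot M\le g-1$ and $L\cdot M-M^2\le\deg\xi\le c$. The Hodge index theorem gives $M^2\le 4$, where equality would force $L=2M$. So $M^2\in\{0,2\}$ and $L\cdot M\le c+M^2$, which is excluded on $\Fcal_g^\circ$.

It remains to rule out a $g^2_7$ when $g=8$. As $C$ has no $g^1_4$, it has no $g^2_6$, so such a series is complete and free of base points. The Mukai vector of $P$ is $(3,L,3)$. A nonzero nef class on $X$ has degree at least $6$, which exceeds the slope $14/3$ of $P$. Hence $P'$ has rank $2$ and degree between $6$ and $9$, and it is stable, so simple. The kernel of $P\to P'$ is a line bundle $M$ of degree $5,6,7$ or $8$. By the Hodge index theorem and the definition of $\Fcal_8^\circ$, applied to $M$ or to $L-M$, we have in these four cases
\[
M^2\le -2,\,0,\,0,\,2\quad\text{and}\quad (L-M)^2\le 2,\,2,\,0,\,0.
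\]
The Mukai vector of the simple sheaf $P'$ has square at least $-2$. Comparing the last components of the Mukai vectors, we get
\[
3\le \tfrac12M^2+1+\tfrac14\big((L-M)^2+2\big),
\]
and this fails in each case.
\end{proof}

The second lemma is a form of the fact that $\Sigma$ is the universal extension of its curve sections, for which see Ciliberto and Dedieu \cite{CD}.

\begin{lemma}\label{lemma:extension}
If $(X,L)\in\Fcal_g^\circ$, then $\bar X\subset\PP^g$ has a presentation, and $G_0$ acts simply transitively on the set of its presentations.
\end{lemma}
\begin{proof}
Let $\Ncal$ be the normal module of $\hat\Sigma$ in $\AA$. We first show that $\Ncal$ is maximal Cohen--Macaulay and generated by the coordinate derivations. Apart from a free summand when $g=6$, it equals $\bigoplus_kH^0(N_\Sigma(k))$, and we apply Bott's theorem. Let $\varrho$ be half the sum of the positive roots.

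For $g=6,8$, the bundle $N_\Sigma(-1)$ is the second exterior power of the universal quotient. After adding $\varrho$, the weight of a twist of it consists of the block $(3,2,0)$, resp.\ $(4,3,1,0)$, and two consecutive integers. If this weight is regular, the two integers lie on the same side of the whole block. For $g=7$, $N_\Sigma^*(2)$ is the dual of the universal subbundle. Its weight plus $\varrho$ is $(5,3,2,1,0)$, and the sums of two entries fill the interval from $1$ to $8$. In these three cases, then, no twist of $N_\Sigma$ has intermediate cohomology. Moreover, $H^0(N_\Sigma(k))$ is zero for $k\le -2$ and irreducible for $k\ge -1$. So the nonzero map from $H^0(\Ocal(1))^*\otimes H^0(\Ocal(k+1))$ to it is onto.

For $g=9$, the tangent bundle has weight plus $\varrho$ equal to $(5,2,1)$. It follows that the only intermediate cohomology of a twist of $\Omega_\Sigma$ is $H^1(\Omega_\Sigma)=\CC$. The cone $\hat\Sigma$ is Lagrangian in $\AA$, so $N_\Sigma(-2)$ is the Atiyah extension of $\Ocal$ by $\Omega_\Sigma$, which kills this group. Again no twist of $N_\Sigma$ has intermediate cohomology. The kernel of $\AA\otimes\Ocal\to N_\Sigma(-1)$ is dual to $N_\Sigma(-1)$, and so this map is onto on the sections of every twist.

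Now let $C\subset\bar X$ be a smooth hyperplane section, given by $t=0$, with ideal $I_C$ and coordinate ring $R_C$. Let $i$ be a presentation of $C$. As the pull-back preserves the codimension, $i^*\Ncal$ is a maximal Cohen--Macaulay $R_C$-module. Since $C$ is smooth, $i$ sends its punctured cone to the smooth part of $\hat\Sigma$. So the natural map
\[
i^*\Ncal\to\Hom(I_C,R_C)
\]
is an isomorphism outside the vertex. Both sides have depth $2$, hence it is an isomorphism. Thus the coordinate derivations of $\AA$ generate $\Hom(I_C,R_C)$.

The cone over $\bar X$ is a flat graded deformation of the cone over $C$, with parameter $t$. So is the preimage of $\hat\Sigma$ under any graded extension of $i$ to $\CC^{g+1}$. If the two agree modulo $t^k$, their difference modulo $t^{k+1}$ is an element of degree $-k$ of $\Hom(I_C,R_C)$. By the above we can remove it by adding a multiple of $t^k$ to the extension. Doing so for $k=1,2$ gives a presentation of $\bar X$, because both ideals are generated by quadrics.

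We turn to transitivity. For $g\ge 7$, Mukai's theorem lets us assume that two presentations agree on $t=0$. They then differ by $tv$, where $v\in\AA$ maps to zero in $\Hom(I_C,R_C)$. But the part of degree $-1$ of $i^*\Ncal$ is $\AA$ itself, and so $v=0$. For $g=6$, the resolution of $\bar X$ is the tensor product of the Pfaffian complex and the Koszul complex of a sixth quadric. Its linear syzygies single out the span of the Pfaffians. This span determines the skew matrix up to $\GL_5$ by \cite{BE}, and it determines the sixth quadric up to a scalar and a combination of Pfaffians. All these changes lie in $G_0$.

Finally, a presentation identifies the degree $2$ part $I_2$ of the ideal of $\hat\Sigma$ with the space of quadrics through $\bar X$. An element of $G_0$ that fixes it therefore acts trivially on $I_2$. Such an element is a scalar on the span of $\hat\Sigma$, and since it fixes the presentation, it is the identity.
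\end{proof}

\begin{proof}[Proof that $\Fcal_g^\circ$ is tautological]
Let $\Hcal$ be the smooth open subset of the Hilbert scheme of $\PP^g$ that parametrizes the surfaces $\bar X$ with $(X,L)\in\Fcal_g^\circ$. Their presentations form an open subset $U$ of the vector space of graded maps $\CC^{g+1}\to\AA$. By Lemma \ref{lemma:extension}, the fibers of the surjection $U\to\Hcal$ are free $G_0$-orbits. Both varieties are smooth, so this is a principal bundle. With $G=\GL_{g+1}\times G_0$, it follows that $U$ is a linear family over $\Fcal_g^\circ$ and that the universal surface defines a lift to $[U/G]$.

The first factor of $G$ contributes the Chern classes of $V=\pi_*\Lcal$. The representation $I_2$ of $G_0$ gives the bundle $Q$ of quadrics through $\bar X$. The representation $J$ on the linear syzygies of $\hat\Sigma$ gives the bundle of linear syzygies of $\bar X$. In K-theory these two bundles are
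\[
\sym^2V-\pi_*\Lcal^2\quad\text{and}\quad Q\otimes V-\sym^3V+\pi_*\Lcal^3 .
\]
So all three have tautological Chern classes by (A).

It remains to see that the Chern classes of $I_2$ and $J$ generate $A^\pt(BG_0)$. Their first Chern classes span the characters, so we may restrict to the semisimple part of a Levi subgroup. For $g=6$, $J$ is the standard representation of $\SL_5$ or its dual. For $g=7$, $I_2$ is the standard representation of $\mathrm{Spin}_{10}$ and gives the Pontryagin classes, while $J$ is a half-spin representation, whose $\ch_5$ is half the Euler class up to sign. For $g=8$ and $g=9$, $I_2$ is $\wedge^2W$, resp.\ $\sym^2W$, for a standard representation $W$ of $\SL_6$, resp.\ $\mathrm{Sp}_6$. Modulo products, $\ch_k(I_2)$ is then $(6-2^{k-1})\ch_k(W)$, resp.\ $(6+2^{k-1})\ch_k(W)$, and these factors never vanish.
\end{proof}

This completes the proof of Theorem \ref{thm:high}. Together with Theorem \ref{thm:low}, it gives:

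\begin{corollary}\label{cor:main}
For $2\le g\le 9$, the ring $A^\pt(\Fcal_g)$ is finite dimensional and equal to $R^\pt(\Fcal_g)$.
\end{corollary}

\begin{corollary}
For $2\le g\le 9$, the pure cohomology $W_kH^k(\Fcal_g)$ vanishes for odd $k$ and is spanned by Noether--Lefschetz loci for even $k$.
\end{corollary}
\begin{proof}
Let $\Fcal'\to\Fcal_g$ be a finite cover by a smooth variety, and let $T$ be a smooth projective compactification of $\Fcal'$. For a linear family $U$, the group $A_G^\pt(U\times T)$ is spanned by products of characteristic classes and classes on $T$. So Lemma \ref{lemma:orbit} and excision, applied to the products of our strata with $T$, show that $A^\pt(\Fcal_g)\otimes A^\pt(T)\to A^\pt(\Fcal_g\times T)$ is onto. In particular, the graph of $\Fcal'\to\Fcal_g$ is a sum of exterior products. The map $H^k(T)\to H^k(\Fcal_g)$ that it induces therefore has its image in the span of the algebraic classes. This map is restriction to $\Fcal'$ followed by the trace, and so its image is $W_kH^k(\Fcal_g)$.
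\end{proof}

\begin{question}
Is $A^\pt(\Fcal_{10})$ tautological? Our arguments do not decide this. One would need a Mukai model for every Brill--Noether general surface of genus $10$, a problem left open in \cite{BKM}. One would also have to treat the double planes with $L\cdot D=8$, for which $\sigma_*L$ need not be locally free.
\end{question}

\begin{thebibliography}{99}

\bibitem{AE} V.~Alexeev, P.~Engel, \emph{On lattice-polarized K3 surfaces}, arXiv:2505.22557.

\bibitem{BKM} A.~Bayer, A.~Kuznetsov, E.~Macr\`i, \emph{Mukai models of Fano varieties}, arXiv:2501.16157.

\bibitem{BLMM} N.~Bergeron, Z.~Li, J.~Millson, C.~Moeglin, \emph{The Noether--Lefschetz conjecture and generalizations}, Invent. Math. 208 (2017).

\bibitem{BKPS} R.~Borcherds, L.~Katzarkov, T.~Pantev, N.~Shepherd-Barron, \emph{Families of K3 surfaces}, J. Algebraic Geom. 7 (1998).

\bibitem{BE} D.~Buchsbaum, D.~Eisenbud, \emph{Algebra structures for finite free resolutions, and some structure theorems for ideals of codimension 3}, Amer. J. Math. 99 (1977).

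\bibitem{CK} S.~Canning, B.~Kong, \emph{The Chow rings of moduli spaces of elliptic surfaces over $\PP^1$}, arXiv:2110.04928.

\bibitem{CL} S.~Canning, H.~Larson, \emph{The Chow rings of the moduli spaces of curves of genus 7, 8, and 9}, J. Algebraic Geom. 33 (2024).

\bibitem{COP} S.~Canning, D.~Oprea, R.~Pandharipande, \emph{The Chow ring of the moduli space of degree 2 quasi-polarized K3 surfaces}, arXiv:2307.09284.

\bibitem{Ca} G.~Casnati, \emph{Covers of algebraic varieties II}, J. Algebraic Geom. 5 (1996).

\bibitem{CE} G.~Casnati, T.~Ekedahl, \emph{Covers of algebraic varieties I}, J. Algebraic Geom. 5 (1996).

\bibitem{CD} C.~Ciliberto, T.~Dedieu, \emph{K3 curves with index $k>1$}, arXiv:2012.10642.

\bibitem{FL} C.~Fontanari, E.~Looijenga, \emph{A perfect stratification of $\Mcal_g$ for $g\le 5$}, Geom. Dedicata 136 (2008).

\bibitem{GLT} F.~Greer, Z.~Li, Z.~Tian, \emph{Picard groups on moduli of K3 surfaces with Mukai models}, Int. Math. Res. Not. (2015).

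\bibitem{HT} D.~Huybrechts, R.~Thomas, \emph{Deformation-obstruction theory for complexes via Atiyah and Kodaira--Spencer classes}, Math. Ann. 346 (2010).

\bibitem{JK} T.~Johnsen, A.~L.~Knutsen, \emph{K3 projective models in scrolls}, Lecture Notes in Math. 1842, Springer, 2004.

\bibitem{KL} A.~L.~Knutsen, A.~F.~Lopez, \emph{A sharp vanishing theorem for line bundles on K3 or Enriques surfaces}, Proc. Amer. Math. Soc. 135 (2007).

\bibitem{La} R.~Lazarsfeld, \emph{Brill--Noether--Petri without degenerations}, J. Differential Geom. 23 (1986).

\bibitem{Liu} Y.~Liu, \emph{The cohomology of spherical vector bundles on K3 surfaces}, arXiv:2210.11030.

\bibitem{MOP} A.~Marian, D.~Oprea, R.~Pandharipande, \emph{Segre classes and Hilbert schemes of points}, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017).

\bibitem{Mu87} S.~Mukai, \emph{On the moduli space of bundles on K3 surfaces I}, in: Vector bundles on algebraic varieties (Bombay, 1984), Tata Inst. Fund. Res., 1987.

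\bibitem{Mu93} S.~Mukai, \emph{Curves and Grassmannians}, in: Algebraic geometry and related topics (Inchon, 1992), Int. Press, 1993.

\bibitem{Mu95} S.~Mukai, \emph{Curves and symmetric spaces I}, Amer. J. Math. 117 (1995).

\bibitem{Mu10} S.~Mukai, \emph{Curves and symmetric spaces II}, Ann. of Math. 172 (2010).

\bibitem{PY} R.~Pandharipande, Q.~Yin, \emph{Relations in the tautological ring of the moduli space of K3 surfaces}, J. Eur. Math. Soc. 22 (2020).

\bibitem{SD} B.~Saint-Donat, \emph{Projective models of K3 surfaces}, Amer. J. Math. 96 (1974).

\bibitem{Sh} I.~Shatova, \emph{Brill--Noether generality of curves and K3 surfaces}, arXiv:2601.14709.

\bibitem{Vi} A.~Vistoli, \emph{Chow groups of quotient varieties}, J. Algebra 107 (1987).

\end{thebibliography}

\end{document}
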